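\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Cl}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tm}{T_{\rm mix}}
\newcommand{\Tr}{T_{\rm rel}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[A power law bound for Swendsen-Wang dynamics]{A Power Law Bound of Order 1/3 for Swendsen-Wang Dynamics on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long, Nachmias, Ning and Peres proved that the Swendsen-Wang dynamics for the critical Ising model on $K_n$ mixes in $\Theta(n^{1/4})$ steps, and it is conjectured that no Ising ferromagnet on $n$ vertices is slower. The best known general bound on the relaxation time is $O(nm)$, where $m$ is the number of edges. We show that the relaxation time is $O(n^{1/3})$ on every graph and at every temperature. From a warm start we obtain the conjectured bound $O(n^{1/4})$ whenever the specific heat is bounded, which on every graph is the case at most temperatures. We also show that the zero-field Ising model at any fixed temperature can be sampled in time $\widetilde O(m+n^{5/3})$.
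\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Swendsen-Wang (SW) algorithm \cite{SW} samples from the Ising and Potts models by recoloring whole clusters at once. With three or more colors it can take superpolynomial time \cite{GJ}. For the Ising model it is believed to be fast on every graph and at every temperature, and the question is how fast.

Improving on Cooper, Dyer, Frieze and Rue \cite{CDFR}, Long, Nachmias, Ning and Peres \cite{LNNP} answered this for the complete graph $K_n$. The mixing time there has order $1$ above the critical temperature, $\log n$ below it and $n^{1/4}$ at it. A conjecture usually attributed to Peres (see \cite{BCV,GuJ}) says that this is the worst case: the mixing time should be $O(n^{1/4})$ on every graph with $n$ vertices.

The known general bounds are far from this. Guo and Jerrum \cite{GuJ} proved the first polynomial one. Feng, Guo and Zhang \cite{FGZ} recently showed that the single-edge random-cluster dynamics on a graph with $m$ edges mixes in $O(nm\log m)$ updates. Combined with Ullrich's comparison \cite{U}, their theorem bounds the relaxation time of SW by $O(nm)$, which lies between $n^2$ and $n^3$ for a connected simple graph. We know of no better general bound. Much more is known on bounded-degree graphs in the tree uniqueness region \cite{BCV} or with an external field \cite{CJMYZ}. In the other direction, Miao \cite{Mi} found critical cubic graphs on which $\Omega(n^{1/8})$ steps are needed.

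In this paper we prove that the relaxation time is $O(n^{1/3})$ for all graphs and all ferromagnetic couplings. The main step is an upper bound in terms of the specific heat, a counterpart to the lower bound of Li and Sokal \cite{LS}. When the specific heat is bounded, it gives the conjectured exponent $1/4$ from a warm start. We do not prove the conjecture itself: from the worst starting configuration our bound on the mixing time is only $O(n^{4/3})$.

\section{Statement of the results}

Let $G=(V,E)$ be a finite graph with $n$ vertices and couplings $J_e\in[0,\infty)$. Loops and parallel edges are allowed. The Ising measure on $\{-1,1\}^V$ is
$$\mu(\sigma)\propto e^{-H(\sigma)},\qquad H(\sigma)=\sum_{e=uv}J_e(1-\sigma_u\sigma_v).$$
Inverse temperature $\beta$ corresponds to $J_e\equiv\beta$. One step of the SW dynamics from $\sigma$ has two parts.
\begin{enumerate}
\item[1.] Open each edge $e=uv$ with $\sigma_u=\sigma_v$ independently with probability $1-e^{-2J_e}$. Call the set of open edges $\omega$.
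\item[2.] Give the clusters of $\omega$ independent uniform signs.
\end{enumerate}
The transition matrix $P$ is reversible for $\mu$ and has nonnegative spectrum. Write $\Tr$ for the inverse of its spectral gap, and $\Tm$ for the least $t$ such that $\|P^t(\sigma,\cdot)-\mu\|_{\rm TV}\le1/4$ for all $\sigma$. The letter $C$ denotes universal constants, whose value may change from line to line.

\begin{theorem}\label{main}
For every graph on $n$ vertices and all ferromagnetic couplings,
\begin{enumerate}
\item[(i)] $\Tr\le Cn^{1/3}$,
\item[(ii)] $\Var_\mu H\le Cn^{4/3}$,
\item[(iii)] $\Tm\le Cn^{4/3}$.
\end{enumerate}
\end{theorem}

The specific heat is $n^{-1}\Var_\mu H$. Put
$$K=(n+\Var_\mu H)^{1/4}.$$

\begin{theorem}\label{warm}
\begin{enumerate}
\item[(i)] If the initial distribution satisfies $\nu\le a\mu$, then for all $t\ge1$,
$$\|\nu P^t-\mu\|_{\rm TV}\le Ca\sqrt{K/t}.$$
\item[(ii)] Fix couplings $J^0$ and let $J=\beta J^0$. For every $\beta_0>0$ and $\alpha\in(0,1)$, we have $K\le(5n/\alpha)^{1/4}$ for all $\beta\in[\beta_0,2\beta_0]$ outside a set of Lebesgue measure at most $\alpha\beta_0$.
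\end{enumerate}
\end{theorem}

The time scale in (i) is the right one on the critical complete graph. There $K$ has order $n^{1/4}$, and by \cite{LNNP} the magnetization needs order $n^{1/4}$ steps to move across its equilibrium window.

Our last result concerns the random-cluster measure $\varphi$, the law of $\omega$ when $\sigma\sim\mu$. In the \emph{random-cluster dynamics} each edge is resampled at rate one from its conditional law under $\varphi$.

\begin{theorem}\label{rc}
Let $G$ have $m\ge1$ edges and let $J_e\equiv\beta>0$. Started from the empty configuration, the random-cluster dynamics is within total variation distance $\varepsilon\in(0,1)$ of $\varphi$ by time
$$C_\beta\big(n^{2/3}+\log m+n^{1/3}\log(1/\varepsilon)\big).$$
Consequently $\mu$ can be sampled with error $\varepsilon$ in time $\widetilde O_\beta(m+n^{5/3})$, where $\widetilde O$ hides powers of $\log(n/\varepsilon)$.
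\end{theorem}

The best previous running time for general graphs and temperatures is $\widetilde O_\beta(m+n^2)$, from \cite{FGZ}.

\subsection{Ising model estimates}
We use two classical facts about ferromagnets. Write $\sigma_A=\prod_{v\in A}\sigma_v$. The \emph{Griffiths inequalities} \cite{KS} state that $\langle\sigma_A\rangle\ge0$ and $\Cov(\sigma_A,\sigma_B)\ge0$ when all external fields are nonnegative. In particular $\langle\sigma_A\rangle$ increases with the fields. The \emph{Lee-Yang theorem}, in the form given by Newman \cite{N}, states that in zero field, for $Y=\sum_v\delta_v\sigma_v$ with all $\delta_v\ge0$,
\begin{equation}\label{LY}
\langle e^{sY}\rangle=\prod_k\Big(1+\frac{s^2}{y_k^2}\Big),\qquad 0<y_1\le y_2\le\cdots,\qquad \sum_ky_k^{-2}<\infty .
\end{equation}
The product is empty if $Y=0$.

Two of our estimates concern the equilibrium model only. Theorem \ref{main}(ii) bounds the specific heat of every ferromagnet by $Cn^{1/3}$. Lemma \ref{linear}(ii) writes the third cumulant of a weighted magnetization as $-2$ times an expected sum of cubes of nonnegative numbers. That this cumulant is nonpositive is the inequality of Griffiths, Hurst and Sherman \cite{GHS}.

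\section{Mixing time preliminaries}

Let $\sigma\sim\mu$, and let $\omega$ and $\sigma'$ be produced by one SW step. Given $\omega$, both $\sigma$ and $\sigma'$ assign independent uniform signs to the clusters \cite{ES}. Hence the Dirichlet form is
$$\EE(F)=\tfrac12\E\big(F(\sigma)-F(\sigma')\big)^2=\E\Var(F\mid\omega),$$
and $\Tr$ is the best constant in $\Var F\le\Tr\,\EE(F)$. We will use the standard bound
\begin{equation}\label{spectral}
\|P^t(\sigma,\cdot)-\mu\|_{\rm TV}\le\mu(\sigma)^{-1/2}e^{-t/\Tr},
\end{equation}
see \cite[Chapter 12]{LP}. The next two lemmas are the usual arguments of Nash and of Maz'ya (see \cite{BCLS}).

\begin{lemma}\label{nash}
Suppose $(\Var F)^2\le B\,\EE(F)$ for all $F$ with values in $[0,1]$. If $\nu\le a\mu$, then $\|\nu P^t-\mu\|_{\rm TV}\le a\sqrt{B/t}$.
\end{lemma}

\begin{proof}
Let $F=a^{-1}d\nu/d\mu$ and $x_t=\Var(P^tF)$. Since the spectrum is nonnegative, $x_t-x_{t+1}\ge\EE(P^tF)\ge x_t^2/B$. Thus $1/x_{t+1}\ge1/x_t+1/B$, and so $x_t\le B/t$. The distance is at most $a\sqrt{x_t}$.
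\end{proof}

\begin{lemma}\label{mazya}
Suppose $\mu(F=1)^2\le B\,(\E F)\,\EE(F)$ for all $F$ with values in $[0,1]$ and $\E F\le1/2$. Then $\Tr\le64B$.
\end{lemma}

\begin{proof}
Let $F\ge0$ satisfy $\mu(F>0)\le1/2$. For $k\in\mathbb Z$ put $F_k=\min\{(2^{-k}F-1)_+,1\}$, so that $\sum_k4^k\EE(F_k)\le\EE(F)$. With $S=\sum_k4^k\mu(F\ge2^k)$, the hypothesis and Cauchy-Schwarz give
$$S/4=\sum_k4^k\mu(F_k=1)\le\sqrt{BS\,\EE(F)}.$$
Hence $\E F^2\le4S\le64B\,\EE(F)$. For general $F$, subtract a median and use $\EE(F_+)+\EE(F_-)\le\EE(F)$.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}

If a random variable $X$ satisfies $\E[X\mid\omega]=0$, then $|\E[FX]|\le\|X\|_2\sqrt{\EE(F)}$. We will write covariances of $F$ in the form $\E[FX]$, and we construct $X$ by exploring the clusters of $\omega$ one at a time.

\subsection{Linear observables}
While one cluster is being explored, the unreached spins form an Ising model in a nonnegative field. In this setting, the covariance with a nonnegative linear combination of spins is represented by a variable $X$ whose squared norm is essentially $\E\sum w^2$. Here there is one weight $w\ge0$ for each vertex found. When the cluster is complete the unreached spins are symmetric, and this forces exact formulas for $\E\sum w$ and $\E\sum w^3$ (Lemma \ref{linear}).

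\subsection{General observables}
Any function of the exploration is a difference of two martingales that correspond to lowering the rate at which open edges are found. We produce such a lower rate by ignoring some open edges. The ignored edges act as an external field on the unreached spins. Turning this field on gradually leads from the perturbed measure back to $\mu$, and every infinitesimal step is a linear perturbation.

The key point is that the density along this path stays under control (Lemma \ref{third}). This again comes from symmetry, now together with the Lee-Yang theorem. For a bounded perturbation, the sum of the cubes of all weights is then $O(1)$. The sum of the weights is essentially the change in energy, which is $O(K^2)$. By Cauchy-Schwarz the sum of their squares is $O(K)$. This gives Theorem \ref{warm}(i).

\subsection{Rare events}
Conditioning on part of the exploration gives another ferromagnet. Stopping when a rare event becomes likely therefore upgrades the estimate for bounded functions to $\Tr\le C\sup K$, with the supremum taken over ferromagnets on at most $n$ vertices. The Li-Sokal bound $\Var H\le n\Tr$ then closes the loop and yields the exponent $1/3$.

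\medskip
Several of these devices have precedents. Cluster exploration martingales go back to Aizenman, Kesten and Newman \cite{AKN}, and Hutchcroft \cite{Hu} applied them to the Ising model. Revealing edges gradually is a localization scheme in the sense of Chen and Eldan \cite{CE}, and a scheme of this kind is used for SW in \cite{CJMYZ}. Deducing a Poincar\'e inequality from an interpolation with controlled density is an idea from optimal transport, see \cite{R}.

\section{Exploration process estimates}

\subsection{The exploration process}\label{exploresec}
View each edge $e=uv$ as an interval of length $J_e$. Draw $\sigma\sim\mu$, and place on the intervals independent Poisson processes of intensity $1+\sigma_u\sigma_v$. Let $\omega$ be the set of edges that carry a point. Then $(\sigma,\omega)$ has the same law as before.

Fix an order on the vertices and on the edges. The exploration proceeds in \emph{rounds}. A round begins with the first vertex $r$ not yet reached, called its root. It maintains a set $\Cl$, initially $\{r\}$, and the set $U$ of unreached vertices. At time $t$ it scans, at unit speed, the first edge $e_t$ between $\Cl$ and $U$ that is not yet fully scanned. Let $v_t$ be the endpoint of $e_t$ in $U$. If a point is met, then $v_t$ moves from $U$ to $\Cl$. The round ends when no such edge remains, and at that moment $\Cl$ is the cluster of $r$.

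Let $\F_t$ be the history of the exploration, which does not include the spins. Let $N_t\le n-1$ be the number of points met, and put
$$\xi_t=\sigma_r\sigma_{v_t},\qquad\lambda_t=1+\E[\xi_t\mid\F_{t-}],$$
$$M_t=N_t-\int_0^t(1+\xi_u)\,du,\qquad\widehat M_t=N_t-\int_0^t\lambda_u\,du .$$
Then $M$ is a martingale conditionally on $\sigma$, and $\widehat M$ is an $\F_t$-martingale. All processes are frozen when the exploration ends. For a process $w$ we abbreviate $\int w_t\,dN_t$ to $\sum w$.

We use the elementary calculus of point processes \cite{Br}. The duration, the number of jumps and all integrands below are bounded, so all local martingales are martingales.

\begin{lemma}\label{posterior}
\begin{enumerate}
\item[(i)] Given $\F_t$, the spins and the unscanned points have the law described above for a graph $G_t$. This graph is obtained by contracting the open edges found so far and replacing each other coupling by its unscanned length.
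\item[(ii)] Given $\F_t$ and $\sigma_r=1$, the spins in $U$ form the Ising model on $G[U]$ with field $h$, where $h_v\ge0$ is the unscanned length between $v$ and $\Cl$. In particular $\lambda_t\ge1$.
\item[(iii)] For a function $F$ of the spins, $f_t=\E[F\mid\F_t]$ satisfies $df_t=a_t\,d\widehat M_t$, where $a_t=\Cov(F,\xi_t\mid\F_{t-})/\lambda_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\sigma$, the likelihood of the history is $\exp(-\int_0^t(1+\xi_u)du)\prod(1+\xi_u)$, the product being over the jump times. The exponential subtracts the scanned lengths from the couplings, and the product forces agreement across the edges found. This proves (i) and (ii), with $\lambda_t\ge1$ by Griffiths' inequality. The same formula shows that $f_t'=-\Cov(F,\xi_t\mid\F_{t-})$ between jumps, and that at a jump $f$ becomes $\E[F(1+\xi_t)\mid\F_{t-}]/\lambda_t$. This is (iii).
\end{proof}

Write $H_U$ for the energy of $G[U]$. If a round ends at time $t$, then every edge leaving a completed cluster has been fully scanned. So $H-H_U=\int_0^t(1-\xi_u)du$, and therefore
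\begin{equation}\label{energy}
H-H_U-M_t=2t-N_t,\quad\text{which is $\F_t$-measurable.}
\end{equation}

\subsection{Linear observables}
In the rest of this section we run only the first round and condition on $\sigma_r=1$, so that $\xi_t=\sigma_{v_t}$. The conditioning does not change the law of the exploration. Without a time index, $\F$, $\Cl$, $U$ and $M$ refer to the end of the round. Given $\F$, the spins in $\Cl$ equal $1$ and those in $U$ follow the zero-field Ising measure $\mu_U$ on $G[U]$.

Let $F$ be a function of the spins. For $S\subset V\setminus\{r\}$, set the spins outside $S$ equal to $1$, and project $F$ orthogonally in $L^2(\mu_S)$ onto the span of $\{\sigma_v:v\in S\}$. Let $\gamma(S)$ be the squared norm of this projection.

\begin{lemma}\label{linear}
Let $Y=\sum_{v\ne r}x_v\sigma_v$ with all $x_v\ge0$. There is a predictable process $w\ge0$ such that
\begin{enumerate}
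\item[(i)] $\Cov(F,Y)^2\le\big(\Var Y+\E\sum w^2\big)\,\E\gamma(U)$ for every $F$,
\item[(ii)] $2\,\E\sum w^3=-\E(Y-\E Y)^3$,
\item[(iii)] $\E\sum w=-\Cov(Y,H)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{leeyang}
Let $\psi(s)$ be the logarithm of \eqref{LY}, and let $D=\psi(1/2)-\psi(1)/4$. For $s\in[0,1]$ we have $\psi(s)\ge s^2\psi(1)$ and $|\psi'''(s)|\le CD(1+D)^4$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
Define $w$ and $Y_t$ along each path by the linear equations
$$Y_t=Y+\int_0^tw_u\sigma_{v_u}\,du,\qquad w_t=\Cov(Y_t,\xi_t\mid\F_{t-})/\lambda_t .$$
Their coefficients are bounded, and nonnegative by Griffiths' inequality. So $w$ is bounded and nonnegative. Put $X_t=Y_t-\E[Y_t\mid\F_t]$. By Lemma \ref{posterior}(iii),
$$dX_t=w_t\xi_t\,dt-w_t(\lambda_t-1)\,dt-w_t\,d\widehat M_t=-w_t\,dM_t .$$
Thus the final value is $X=Y-\E Y-\int w\,dM$. Since $M$ is a martingale given $\sigma$,
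$$\E[FX]=\Cov(F,Y),\qquad\E X^2=\Var Y+\E\sum w^2,\qquad\E[XM]=-\E\sum w .$$
On the other hand, by its definition $X$ is a linear combination of $\{\sigma_v:v\in U\}$ with $\F$-measurable coefficients. Part (i) follows by Cauchy-Schwarz.

Given $\F$, the variable $X$ is an odd function of the symmetric spins in $U$, while $H_U$ is even. So \eqref{energy} gives $\E[XM]=\E[XH]=\Cov(Y,H)$, which is (iii). Oddness also gives $\E X^3=0$. Now $X_t$ jumps by $-w_t$ at rate $1+\xi_t$ and has the compensating drift, so
$$\E X^3-\E X_0^3=\E\int(1+\xi_t)\big(3w_t^2X_{t-}-w_t^3\big)\,dt .$$
Since $\E[(1+\xi_t)X_{t-}\mid\F_{t-}]=\lambda_tw_t$, the right side equals $2\E\int\lambda_tw_t^3\,dt=2\E\sum w^3$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{leeyang}]
The first claim follows from the concavity of $\log(1+x)$. For $s\ge0$, the number $\psi'''(s)$ is the third central moment of $Y$ in the field $s\delta$. Representing this field by edges to a root, Lemma \ref{linear}(ii) gives $\psi'''(s)\le0$. Hence
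$$\chi(s)=\psi'(s)-s\psi''(s)=\sum_k\frac{4s^3}{(s^2+y_k^2)^2}$$
is nondecreasing on $[0,\infty)$. Comparing derivatives shows that
$$\log(1+x/4)-\tfrac14\log(1+x)\ge\tfrac3{32}\,x^2/(1+x)^2\qquad(x\ge0).$$
Taking $x=y_k^{-2}$ and summing gives $\chi(1)\le CD$. If $y_1\le1$, then $1/y_1\le\chi(y_1)\le\chi(1)$. So in every case $1/y_1\le1+CD$. For $s\in[0,1]$ we conclude that
\[
0\le-\psi'''(s)=\sum_k\frac{4s(3y_k^2-s^2)}{(s^2+y_k^2)^3}\le12\sum_ky_k^{-4}\le3\chi(1)(1+y_1^{-2})^2\le CD(1+D)^4.\qedhere
\]
\end{proof}

\subsection{Thinning one cluster}\label{thinsec}
Let $b\ge0$ be a predictable process bounded by a constant smaller than $1$, and let
\begin{equation}\label{density}
d\rho_t=-b_t\rho_{t-}\,d\widehat M_t,\qquad\rho_0=1 .
\end{equation}
This is the density of the exploration that meets points at rate $(1-b_t)\lambda_t$ instead of $\lambda_t$. Write $\rho$ for its value at the end of the round. The following is the main estimate of the paper.

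\begin{theorem}\label{oneround}
Suppose $b\le1/3$ and $1/3\le\rho\le3$. Put $\eta=-\E\log\rho$ and $\theta=\E[(\rho-1)(2H-M)]$. Then $\eta,\theta\ge0$, and for every function $F$ of the spins,
$$\big(\E[(\rho-1)F]\big)^2\le C\big(\eta+\sqrt{\eta\theta}\big)\,\E\gamma(U).$$
\end{theorem}

We first realize the density $\rho$ without changing the law of the spins. Let $m_t(g)$ be the mean of $\sigma_{v_t}$ in the Ising model on the currently unreached vertices with field $g$. Thus $\lambda_t=1+m_t(h(t))$. Define $W$ and $\delta$ along each path by
\begin{equation}\label{defW}
\delta_v(t)=\int_0^tW_u\one_{\{v_u=v\}}\,du,\qquad(1-W_t)\big(1+m_t(h(t)+\delta(t))\big)=(1-b_t)\lambda_t .
\end{equation}
This is an ordinary differential equation for $\delta$, with a right side that is Lipschitz on $\{\delta\ge0\}$. On that set Griffiths' inequality gives $b_t\le W_t\le(1+b_t)/2$. So there is a unique solution, $W$ is predictable, and $W\le2/3$ if $b\le1/3$.

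For $s\in[-1,1]$ put
$$\Lambda_s=\exp\Big(s\int W_t(1+\xi_t)\,dt\Big)\prod(1-sW),\qquad R_s=\E[\Lambda_s\mid\F],$$
the product being over the jump times. Then $\E[\Lambda_s\mid\sigma]=1$ and $\E R_s=1$. Under the measure $\PP_s$ with density $\Lambda_s$, the spins keep their law, and given the spins, points are met at rate $(1-sW_t)(1+\xi_t)$.

Let $\delta$ be the final value of $\delta(t)$, and put
$$Y=\sum_{v\in U}\delta_v\sigma_v,\qquad\psi(s)=\log\E[e^{sY}\mid\F],\qquad A=\int W_t\big(1+\one_{\{v_t\in\Cl\}}\big)\,dt .$$
Then
\begin{equation}\label{logR}
\log R_s=sA+\sum\log(1-sW)+\psi(s),
\end{equation}
and $\psi$ is even. Under $\PP_s$ and given $\F$, the spins in $U$ form the Ising model with field $s\delta$. Write $\langle\cdot\rangle_s$ and $\Cov_s$ for this conditional law.

For $s\in[0,1]$, let $G^s$ be $G[U]$ together with a root joined to each $v\in U$ by an edge of coupling $s\delta_v$. Given $\F$, run one round in $G^s$ from this root. Let $\E'_s$ denote expectation over this round, let $U'$ be its unreached set, and let $w$ be the process that Lemma \ref{linear} assigns to $Y$ in $G^s$.

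\begin{lemma}\label{path}
We have $R_1=\rho$. For every function $F$ of the spins,
\begin{equation}\label{interp}
\E[(1-\rho)F]=\int_0^1\E\big[\rho\,\Cov_s(F,Y)\big]\,ds,
\end{equation}
and $\E[R_s\,\E'_s\gamma(U')]=\E\gamma(U)$ for all $s\in[0,1]$.
\end{lemma}

The next two lemmas assume the hypotheses of Theorem \ref{oneround}.

\begin{lemma}\label{third}
Let $Z=\max\{1,R_{1/2},R_{-1}\}$ and $\kappa=\max_{[0,1]}|\psi'''|$. Then $\rho/R_s\le3Z^{1/8}$ for all $s\in[0,1]$, and
$$\E\big[Z\one_{\{Z>2\}}\big]+\E\Big[Z^{1/4}\Big(\kappa+\sum W^3\Big)\Big]\le C\eta .$$
\end{lemma}

\begin{lemma}\label{first}
We have $\ \E\big[\rho\sum W\big]+\int_0^1\E\big[\rho\,\E'_s\sum w\big]\,ds\le\theta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{oneround}]
Jensen's inequality gives $\eta\ge0$, and Lemma \ref{first} gives $\theta\ge0$. Put $Q_s=\psi''(s)+\E'_s\sum w^2$. By Lemma \ref{linear}(i) we have $\Cov_s(F,Y)^2\le Q_s\,\E'_s\gamma(U')$. Hence Lemma \ref{path}, Cauchy-Schwarz and Lemma \ref{third} give
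\begin{equation}\label{cost}
\big(\E[(\rho-1)F]\big)^2\le\E\gamma(U)\int_0^1\E\Big[\frac{\rho^2}{R_s}Q_s\Big]ds\le3\,\E\gamma(U)\int_0^1\E\big[\rho Z^{1/8}Q_s\big]\,ds .
\end{equation}
By Lemma \ref{linear}(ii), $\E'_s\sum w^3\le\kappa/2$. Write $Z^{1/8}x^2=x^{1/2}(Z^{1/4}x^3)^{1/2}$ for $x=W$ and for $x=w$. Then Cauchy-Schwarz and Lemmas \ref{third} and \ref{first} give
\begin{equation}\label{second}
\E\Big[\rho Z^{1/8}\sum W^2\Big]+\int_0^1\E\Big[\rho Z^{1/8}\,\E'_s\sum w^2\Big]ds\le C\sqrt{\eta\theta}.
\end{equation}

It remains to treat $\psi''(s)$. Since $2\psi(1)=\int_0^12(1-u)\psi''(u)\,du$ is an average of $\psi''$, we have $\psi''(s)\le2\psi(1)+\kappa$. The term $\kappa$ contributes at most $C\eta$ to the last integral in \eqref{cost}. Adding \eqref{logR} at $s=1$ and $s=-1$, and using $W\le2/3$,
$$0\le2\psi(1)\le\log(\rho R_{-1})+2\sum W^2 .$$
By Jensen's inequality $\E\log(\rho R_{-1})\le0$, so $\E\psi(1)\le\E\sum W^2$. We use this bound on $\{Z\le2\}$ and the pointwise bound on $\{Z>2\}$, and obtain
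$$\E\big[\rho Z^{1/8}\psi(1)\big]\le C\,\E\Big[\rho Z^{1/8}\sum W^2\Big]+C\,\E\big[Z^{1/8}\log(3Z)\one_{\{Z>2\}}\big]\le C\sqrt{\eta\theta}+C\eta .$$
Together with \eqref{cost} and \eqref{second}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{path}]
As in Lemma \ref{posterior}, under $\PP_1$ and given $\F_t$ the unreached spins have field $h(t)+\delta(t)$. By \eqref{defW}, the $\F_t$-intensity of $N$ under $\PP_1$ is therefore $(1-b_t)\lambda_t$. The intensity determines the law of the exploration, so $R_1=\rho$.

It follows that $\E[\rho\langle F\rangle_1]=\E[\Lambda_1F]=\E F$, whereas $\E[\rho\langle F\rangle_0]=\E[\rho F]$. Since $\frac d{ds}\langle F\rangle_s=\Cov_s(F,Y)$, we get \eqref{interp}.

For the last claim, give each Poisson point an independent uniform mark in $[0,1]$. Run the round, but at time $t$ look only for points whose mark exceeds $sW_t$. The spins and this exploration have the joint law $\PP_s$. Condition on both. The ignored points between $\Cl$ and the vertices $v\in U$ then have independent Poisson counts with means $s\delta_v(1+\sigma_v)$, and the edges of $G[U]$ are untouched. So the rest of the true cluster of $r$ is found by one round in $G^s$. Thus $U'$ is the complement of the true cluster, whose law is that of $U$ under $\PP$.
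\end{proof}

\begin{proof}[Proof of Lemma \ref{third}]
We compare $\log R_s$ with its quadratic interpolation at $-1,0,1$. For $s\in[0,1]$ let
$$\Delta(s)=\log R_s-\frac{s+s^2}2\log\rho+\frac{s-s^2}2\log R_{-1}$$
be the error, and compute it term by term in \eqref{logR}. The linear term contributes nothing. The even function $\psi$ contributes $\psi(s)-s^2\psi(1)$. The third derivative of $s\mapsto\log(1-sW)$ is at most $-W^3/4$ on $[-1,1]$. Hence Lagrange's remainder formula gives
\begin{equation}\label{threepoint}
\Delta(s)\ge\frac{s-s^3}{24}\sum W^3+\big(\psi(s)-s^2\psi(1)\big).
\end{equation}
Both terms are nonnegative, the second by Lemma \ref{leeyang}. Therefore
$$\rho/R_s\le\rho^{1-(s+s^2)/2}R_{-1}^{(s-s^2)/2}\le3Z^{1/8}.$$

Let $\Delta=\Delta(1/2)$, so that $0\le\Delta\le C(1+\log Z)$. Put $\Phi(x)=x-1-\log x\ge0$. Since $\E R_s=1$, we have $\E\Phi(R_s)=-\E\log R_s$. Taking expectations in the definition of $\Delta$ gives
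$$\E\Delta+\E\Phi(R_{1/2})+\tfrac18\E\Phi(R_{-1})=\tfrac38\eta .$$
As $x\le C\Phi(x)$ for $x>2$, it follows that $\E[Z\one_{\{Z>2\}}]\le C\eta$. Splitting according to whether $Z\le2$, we also get $\E[Z^{1/2}\Delta]\le C\eta$. Finally, \eqref{threepoint} and Lemma \ref{leeyang} give $\sum W^3\le C\Delta$ and $\kappa\le C\Delta(1+\Delta)^4\le CZ^{1/4}\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
Let $J(\Cl,v)$ be the total coupling between $\Cl$ and $v\in U$, and note that $J(\Cl,v)\ge\delta_v$. Given $\F$, we have $H=H_U+\sum_{v\in U}J(\Cl,v)(1-\sigma_v)$. The energy of $G^s$ is the same expression with $s\delta_v$ in place of $J(\Cl,v)$. So Lemma \ref{linear}(iii) and Griffiths' inequality give $\E'_s\sum w\le-\Cov_s(Y,H)$. By \eqref{interp},
\begin{equation}\label{first1}
\int_0^1\E\Big[\rho\,\E'_s\sum w\Big]ds\le\E[(\rho-1)H].
\end{equation}

Under $\PP_1$ points are met at rate $(1-W_t)(1+\xi_t)$. Hence
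$$\E\Big[\rho\sum W\Big]\le\E\Big[\Lambda_1\int W_t(1+\xi_t)\,dt\Big]=-\E[\Lambda_1M]=-\E\big[\rho\langle M\rangle_1\big].$$
Griffiths' inequality gives $\langle H_U\rangle_1\le\langle H_U\rangle_0$. By \eqref{energy}, therefore, $\langle M\rangle_0-\langle M\rangle_1\le\langle H\rangle_0-\langle H\rangle_1$. Since $\E M=0$, we obtain
$$\E\Big[\rho\sum W\Big]\le-\E[\rho M]+\E[(\rho-1)H]=\E[(\rho-1)(H-M)].$$
Adding \eqref{first1} finishes the proof.
\end{proof}

\section{Warm starts}

In this section we prove Theorem \ref{warm}. We return to the full exploration and no longer condition on any spin.

\begin{proposition}\label{allrounds}
Let $\rho_t$ solve \eqref{density} through all the rounds, with $0\le b\le1/3$ and $1/2\le\rho_t\le3/2$. Then every function $F$ of the spins satisfies $|\E[(\rho_\infty-1)F]|\le C\sqrt{K\,\EE(F)}$.
\end{proposition}

\begin{theorem}\label{weak}
If $F$ takes values in $[0,1]$, then $\Var F\le C\sqrt{K\,\EE(F)}$.
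\end{theorem}

\begin{proof}[Proof of Theorem \ref{warm}]
Part (i) follows from Theorem \ref{weak} and Lemma \ref{nash}.

For (ii), note that $\E[H\mid\F_\infty]$ is the total coupling between distinct clusters, which is at most the duration of the exploration. Since $\lambda_t\ge1$, this gives $\E H\le\E N_\infty\le n$. Write $H=\beta H^0$. Then $\Var H=-\beta^2\frac d{d\beta}\E_\beta H^0$, and so
$$\int_{\beta_0}^{2\beta_0}\Var H\,d\beta\le4\beta_0^2\,\E_{\beta_0}H^0\le4\beta_0n .$$
By Markov's inequality, $\Var H\le4n/\alpha$ outside a set of measure at most $\alpha\beta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $f_t$ and $a_t$ be as in Lemma \ref{posterior}(iii), so that $|a_t|\le1/2$. Put $x=\Var f_\infty$. Then $\Var F=x+\EE(F)$ and $\EE(F)\le1\le K$, so it suffices to bound $x$.

Let $a^\pm$ be the positive and negative parts of $a$, and let $g_t^\pm=\int_0^ta^\pm\,d\widehat M$. Then $f_t-f_0=g^+_t-g^-_t$ and $\E(g_\infty^+)^2+\E(g_\infty^-)^2=x$. Let $\tau$ be the first time at which $|g^+_t|\ge1$ or $|g^-_t|\ge1$. By optional stopping, $\PP(\tau<\infty)\le x$. As $f_\infty\in[0,1]$, we get $\E(f_\infty-f_\tau)^2\le x/4$, and therefore
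$$\tfrac34x\le\Var f_\tau=\E[Fg_\tau^+]-\E[Fg_\tau^-].$$
The martingales $\rho_t^\pm=1-g^\pm_{t\wedge\tau}/3$ stay in $[1/2,3/2]$. They solve \eqref{density} with
$$b_t=a_t^\pm\one_{\{t\le\tau\}}/(3\rho^\pm_{t-})\in[0,1/3].$$
So Proposition \ref{allrounds} bounds each $|\E[Fg^\pm_\tau]|$ by $C\sqrt{K\,\EE(F)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{allrounds}]
Let $r_j$ be the root of round $j$. Let $\G_j$, $U_j$, $\rho_{(j)}$ and $M_{(j)}$ be the values of $\F_t$, $U$, $\rho_t$ and $M_t$ at the end of that round, with $j=0$ referring to time zero. Rounds after the last one contribute zero to all the sums below.

Given $\G_j$, let $\ell_j$ be the orthogonal projection of $F$ onto the span of $\{\sigma_{r_j}\sigma_v:v\in U_j\}$. Given $\F_\infty$, the signs $\sigma_{r_k}$ are independent and uniform, and $\ell_j$ is a linear combination of the products $\sigma_{r_j}\sigma_{r_k}$ with $k>j$. So the $\ell_j$ are orthogonal to each other and to $\E[F\mid\F_\infty]$. Also $\E[F\ell_j]=\E\ell_j^2$. Bessel's inequality gives
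\begin{equation}\label{bessel}
\sum_j\E\ell_j^2\le\EE(F).
\end{equation}

Given $\G_{j-1}$, round $j$ is a first round in $G[U_{j-1}]$. The relative spins $(\sigma_{r_j}\sigma_v)_{v\in U_{j-1}}$ and the points in this graph are independent of $\sigma_{r_1},\dots,\sigma_{r_j}$. Average $F$ over these $j$ signs, and apply Theorem \ref{oneround} with the density $\rho_{(j)}/\rho_{(j-1)}\in[1/3,3]$. The quantity $\gamma(U_j)$ is then $\E[\ell_j^2\mid\G_j]$. Call the two parameters $\eta_j$ and $\theta_j$. We get
$$\big|\E[(\rho_{(j)}-\rho_{(j-1)})F\mid\G_{j-1}]\big|^2\le C\big(\eta_j+\sqrt{\eta_j\theta_j}\big)\,\E[\ell_j^2\mid\G_{j-1}].$$
Put $\bar\eta=\sum_j\E\eta_j$ and $\bar\theta=\sum_j\E\theta_j$. By Cauchy-Schwarz and \eqref{bessel},
\begin{equation}\label{summed}
\big(\E[(\rho_\infty-1)F]\big)^2\le C\Big(\bar\eta+\sqrt{\bar\eta\bar\theta}\Big)\EE(F).
\end{equation}
The sum defining $\bar\eta$ telescopes, so $\bar\eta=-\E\log\rho_\infty\le\log2$.

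To bound $\bar\theta$, put $\Theta=2H-M_\infty$ and $\Theta_j=2H_{U_{j-1}}-(M_{(j)}-M_{(j-1)})$. Then
$$\Theta-\Theta_j=\big[2(H-H_{U_{j-1}})-M_{(j-1)}\big]-\big[M_\infty-M_{(j)}\big].$$
The second bracket has mean zero given $\G_j$. Up to a $\G_{j-1}$-measurable term, the first bracket is a combination, with $\G_{j-1}$-measurable coefficients, of products $\sigma_u\sigma_v$ where $u$ is in one of the first $j-1$ clusters and $v$ is outside that cluster. These products also have mean zero given $\G_j$. Hence $\E[\Theta-\Theta_j\mid\G_j]$ is $\G_{j-1}$-measurable, and
$$\E[\rho_{(j-1)}\theta_j]=\E\big[(\rho_{(j)}-\rho_{(j-1)})\Theta_j\big]=\E\big[(\rho_{(j)}-\rho_{(j-1)})\Theta\big].$$
Recall that $\theta_j\ge0$, and note that $\E M_\infty^2=\E N_\infty\le n$. Summing over $j$ gives
$$\bar\theta\le2\,\E[(\rho_\infty-1)\Theta]\le\sqrt{\Var\Theta}\le2\sqrt{\Var H}+\sqrt n\le3K^2 .$$
Substituting in \eqref{summed} completes the proof.
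\end{proof}

\section{The relaxation time}

In this section we prove Theorem \ref{main}. Fix $n$ and $J_*<\infty$. Let $\mathcal M$ be the class of ferromagnets with at most $n$ vertices and total coupling at most $J_*$. Let $V_*$ be the supremum of $\Var H$ over $\mathcal M$, which is finite, and put $K_*=(n+V_*)^{1/4}$.

\begin{proposition}\label{strong}
Every model in $\mathcal M$ satisfies $\Tr\le CK_*$.
\end{proposition}

\begin{lemma}\label{burnin}
From any starting configuration, after $\lceil\log_2(16n^2)\rceil$ steps the SW chain has energy at most $16n$ with probability at least $7/8$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{energy}, the variable $H-M_\infty$ is $\F_\infty$-measurable, so $\EE(H)\le\E M_\infty^2\le n$. Thus $\Var H\le n\Tr$, which is the Li-Sokal bound \cite{LS}. Proposition \ref{strong} now gives
$$V_*\le Cn(n+V_*)^{1/4}.$$
Since $V_*$ is finite, it follows that $V_*\le Cn^{4/3}$ and $K_*\le Cn^{1/3}$. The constants do not depend on $J_*$, so (i) and (ii) follow.

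As $H\ge0$, a configuration with $H(\sigma)\le16n$ has $\mu(\sigma)\ge2^{-n}e^{-16n}$. Lemma \ref{burnin} and \eqref{spectral} then give $\Tm\le Cn\Tr$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{strong}]
We check the hypothesis of Lemma \ref{mazya}. Let $F$ take values in $[0,1]$, with $\E F\le1/2$. Put $f_t=\E[F\mid\F_t]$ and $\tau=\inf\{t\ge0:f_t\ge1/4\}$, so that $\PP(\tau<\infty)\le4\E F$. A jump replaces $f_{t-}$ by $\E[F(1+\xi_t)\mid\F_{t-}]/\lambda_t\le2f_{t-}$. Hence $f_\tau\le1/2$, whether or not $\tau$ is finite. It follows that
$$\mu(F=1)\le4\,\E(F-f_\tau)^2=4\,\E\Var(F\mid\F_\tau).$$
The event $\{\tau=\infty\}$ contributes at most $4\EE(F)$.

On $\{\tau<\infty\}$, Lemma \ref{posterior}(i) shows that the conditional model $G_\tau$ belongs to $\mathcal M$. The Dirichlet form of $F$ in that model is $\EE_\tau=\E[\Var(F\mid\F_\infty)\mid\F_\tau]$, which has mean $\EE(F)$. Theorem \ref{weak} gives $\Var(F\mid\F_\tau)\le C\sqrt{K_*\EE_\tau}$. By Cauchy-Schwarz and the bound $\EE(F)\le\E F$,
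\[
\mu(F=1)\le4\EE(F)+C\sqrt{K_*\,\PP(\tau<\infty)\,\EE(F)}\le C\sqrt{K_*\,(\E F)\,\EE(F)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{burnin}]
Delete loops and merge parallel edges, so that there are at most $n^2$ edges. Call an edge satisfied if its endpoints agree. Generate the percolation step by opening each satisfied edge at rate $2J_e$ during one unit of time. The number of clusters falls at a rate equal to twice the total coupling of the satisfied edges that join distinct clusters. This rate is nonincreasing in time, and the total fall is less than $n$. So the satisfied edges that end up between distinct clusters have expected total coupling at most $n/2$. Their expected contribution to the new energy is thus at most $n/2$.

An unsatisfied edge becomes satisfied in the next step with probability $1/2$. Let $H'_t$ be the part of the energy at step $t$ that comes from edges which have been satisfied at some step up to $t$. Then $H_0'=0$ and $\E H'_{t+1}\le\frac12\E H'_t+\frac n2$, so $\E H'_t\le n$. The probability that some edge has never been satisfied is at most $n^22^{-t}$, which is at most $1/16$ at the stated time. Markov's inequality finishes the proof.
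\end{proof}

\section{Fast sampling with the random-cluster dynamics}

In this section we prove Theorem \ref{rc}, so $J_e\equiv\beta$. The Dirichlet form of the random-cluster dynamics is
$$\DD(f)=\sum_e\E\Var(f\mid\omega_{-e}),$$
where $\omega_{-e}$ is the configuration off $e$. We use three standard facts \cite{Gr}: random-cluster measures with $q=2$ satisfy the FKG inequality, the dynamics is monotone, and given $\omega_{-e}$ the edge $e$ is open with probability between $\tanh\beta$ and $1-e^{-2\beta}$.

\begin{lemma}\label{entropy}
If $f>0$ is a decreasing function of $\omega$ with $\E f^2=1$, then
$$\E[f^2\log f^2]\le C_\beta\big(\sqrt{n\DD(f)}+\DD(f)\big).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{rc}]
We first bound the spectral gap by a comparison of the kind made in \cite{U}. The chains $\sigma\to\omega\to\sigma'$ and $\omega\to\sigma\to\omega'$ have the same nonzero eigenvalues, so $\Var f\le\Tr\,\E\Var(f\mid\sigma)$. The edges are independent given $\sigma$, so the Efron-Stein inequality gives
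$$\E\Var(f\mid\sigma)\le\sum_e\E\Var(f\mid\sigma,\omega_{-e})\le\DD(f).$$
By Theorem \ref{main}, we conclude that $\Var f\le Cn^{1/3}\DD(f)$.

Let $u_t$ be the density with respect to $\varphi$ of the chain started from $\emptyset$. By reversibility, $u_t(\omega)$ is proportional to the probability of moving from $\omega$ to $\emptyset$ in time $t$. So for $t>0$ it is positive and decreasing. Put $y(t)=\log\E u_t^2$ and $f=u_t/\|u_t\|_2$. Then $y'=-2\DD(f)$, and Jensen's inequality gives $\E[f^2\log f^2]\ge-2\log\E f=y$. By Lemma \ref{entropy},
$$y'\le-c_\beta\min\{y,\,y^2/n\}$$
for some $c_\beta>0$. Also $y(0)=-\log\varphi(\emptyset)\le2\beta m$. Hence $y\le n^{1/3}$ by time $C_\beta(\log m+n^{2/3})$. After a further time $Cn^{1/3}(n^{1/3}+\log(1/\varepsilon))$, the spectral gap gives $\Var u_t\le\varepsilon^2$. This is the first claim.

For the sampler we follow \cite{FGZ}. Their Theorem 2 reduces the problem, in time $O(m\log^2n+n)$ and with error $\varepsilon$, to a multigraph with the same $\beta$, at most $n$ vertices and $O_\beta(n\log(n/\varepsilon))$ edges. On this graph the first claim requires a Poisson number of updates with mean $\widetilde O_\beta(n^{5/3})$. Capping this number at $\widetilde O_\beta(n^{5/3})$ adds an error of at most $\varepsilon$. Each update takes amortized polylogarithmic time using dynamic connectivity \cite{HLT}. Giving uniform signs to the final clusters produces the sample, and rescaling $\varepsilon$ finishes the proof.
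\end{proof}

\begin{proof}[Proof of Lemma \ref{entropy}]
Let $\Q$ have density $f^2(\omega)$ with respect to $\PP$, and put $\rho_t=\E[f^2\mid\F_t]$. Under $\Q$ the cluster signs are still uniform given the points. If a point is met at time $t$, then $\rho$ jumps to
$$\rho^*_t=\E[f^2\mid\F_{t-},\,e_t\in\omega]=\E\big[(1+\xi_t)f^2(\omega\cup e_t)\mid\F_{t-}\big]/\lambda_t .$$
So $\rho_t$ solves \eqref{density} with $1-b_t=\rho^*_t/\rho_{t-}$. Lemma \ref{posterior}(i) and the FKG inequality give $b_t\ge0$, and $b$ is bounded away from $1$ because $f>0$. In each round, define $W$, $A$, $\Lambda_s$ and $R_s$ as in Section \ref{thinsec}. By Lemma \ref{path}, $R_1$ is the conditional density of that round under $\Q$.

The rate of $N$ under $\Q$ is $(1-b_t)\lambda_t=\E_\Q[1+\xi_t\mid\F_{t-}]-q_t$, where
$$q_t=\E_\Q\Big[(1+\xi_t)\Big(1-\frac{f^2(\omega\cup e_t)}{f^2(\omega)}\Big)\Bigm|\F_{t-}\Big]\ge0 .$$
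Each edge is scanned for time at most $\beta$, and $1-x^2\le2(1-x)$. Hence
$$I:=\E_\Q\int q_t^2\,dt\le16\beta\sum_e\E\big(f(\omega)-f(\omega\cup e)\big)^2\le\frac{16\beta}{\tanh\beta}\,\DD(f).$$

With integrals and sums running over all the rounds, put $S=\E_\Q\int W_t^2\,dt$ and $g=\E_\Q\int W_tq_t\,dt$. Then $g\le\sqrt{SI}$. If $\bar A$ is the sum of $A$ over the rounds, then the formula for the rate gives $g=\E_\Q[\bar A-\sum W]$. In each round $\E_\Q\log(R_1/R_{-1})\ge0$, since this is an average of relative entropies. By \eqref{logR},
$$\log(R_1/R_{-1})=2A-\sum\log\frac{1+W}{1-W}\le2\Big(A-\sum W\Big)-\frac23\sum W^3 .$$
Therefore $\E_\Q\sum W^3\le3g$. The rate of $N$ under $\Q$ is at least $1-q_t$, because $\E_\Q[\xi_t\mid\F_{t-}]$ is a connection probability. So by H\"older's inequality,
$$S\le\E_\Q\sum W^2+g\le n^{1/3}(3g)^{2/3}+g .$$
Together with $g\le\sqrt{SI}$, this gives $S\le C(\sqrt{nI}+I)$.

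In each round, conditionally on the earlier ones, Jensen's inequality gives
$$\E[R_1\log R_1]\le\E[\Lambda_1\log\Lambda_1]=\E\Big[\Lambda_1\int(1+\xi_t)\big((1-W_t)\log(1-W_t)+W_t\big)dt\Big].$$
The integrand is at most $2W_t^2$. Summing over the rounds, $\E[\rho_\infty\log\rho_\infty]\le2S$.

Finally, given $\F_\infty$, the undetermined edges lie inside clusters and are open independently with probability $1-e^{-2\beta}$. The logarithmic Sobolev inequality for products of two-point spaces \cite{DSC} gives
$$\E[f^2\log(f^2/\rho_\infty)]\le C_\beta\sum_e\E\Var(f\mid\F_\infty,\omega_{-e})\le C_\beta\DD(f).$$
Adding the last two bounds proves the lemma.
\end{proof}

\end{document}
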